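\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{parskip}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{defi}{Definition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\numberwithin{defi}{section}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Embedded minimal surfaces with arbitrary distribution]{Embedded minimal surfaces with arbitrary limiting distribution}
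\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for a generic metric on a closed three-manifold, every stationary varifold of unit mass is a limit of connected embedded closed minimal surfaces, normalized by their areas. In particular, there is a sequence of such surfaces that equidistributes in the Grassmann bundle. This answers a question of Marques--Neves--Song in dimension three.
\end{abstract}

\maketitle

\section{Introduction}

Our main result lists all the ways in which embedded minimal surfaces of large area can be distributed in a generic three-manifold:

\begin{theo}\label{theo:main}
Let $M$ be a connected closed $3$-manifold and let $g$ be a generic smooth metric on $M$. A varifold $V$ of unit mass is stationary if and only if there are connected, embedded, closed minimal surfaces $\Sigma_j\subset (M,g)$ with
\[
\area(\Sigma_j)\to\infty\qquad\text{and}\qquad |\Sigma_j|/\area(\Sigma_j)\to V.
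\]
\end{theo}

The terminology is as follows.

\begin{defi}
Let $G$ be the bundle of unoriented planes $P\subset T_xM$. A \emph{varifold} is a finite measure on $G$, and convergence is weak convergence. A varifold $V$ is \emph{stationary} if $\int \Div_PX\,dV=0$ for every vector field $X$. For an immersed surface $\Sigma$, we write $|\Sigma|$ for the image of its area measure under $p\mapsto T_p\Sigma$.
\end{defi}

No rectifiability is assumed. A property is generic if it holds on a residual set of metrics in the $C^\infty$ topology. Stationarity passes to limits, so the content of Theorem \ref{theo:main} is that there is no other restriction. The uniform measure on $G$ is stationary, and so is $|S|$ for a minimal surface $S$. This gives two special cases.

\begin{coro}\label{coro:main}
For a generic metric on $M$:
\begin{enumerate}
\item there are connected embedded closed minimal surfaces $\Sigma_j$ whose normalized varifolds converge to the uniform probability measure on $G$, and
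\item for every closed immersed minimal surface $S$, stable or not, there are connected embedded closed minimal surfaces, with area tending to infinity, whose normalized varifolds converge to that of $S$.
\end{enumerate}
\end{coro}

In dimensions $3$ to $7$, Chodosh--Mantoulidis \cite{CM} found connected embedded minimal hypersurfaces of unbounded area for every bumpy metric. Li \cite{Li} made the index unbounded as well, and Stevens--Sun \cite{SS} treated many non-bumpy metrics, building on Song's solution of Yau's conjecture \cite{Song}. For generic metrics, the Weyl law \cite{LMN} led to the density theorem of Irie--Marques--Neves \cite{IMN} and to the theorem of Marques--Neves--Song \cite{MNS} that some sequence of minimal hypersurfaces equidistributes in $M$ on average. Song--Zhou \cite{SZ} showed that generically there are also sequences concentrating on any given two-sided stable hypersurface. In closed hyperbolic three-manifolds, the limits of nearly geodesic immersed surfaces were classified by Al Assal \cite{AA}; see also \cite{KMS}.

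Marques--Neves--Song asked whether equidistribution also holds in the Grassmann bundle. De Rosa--Halavati \cite{DH} recently obtained this for hypersurfaces that are stationary for anisotropic energies converging to area. Corollary \ref{coro:main}(1) answers the question for minimal surfaces in dimension three, and no averaging over the sequence is needed.

Theorem \ref{theo:main} will be deduced from two statements about a special class of immersions. A point $p$ of an immersed surface $\iota:\Sigma\to M$ is \emph{simple} if $\iota^{-1}(\iota(p))=\{p\}$, and \emph{multiple} otherwise.

\begin{defi}\label{defi:tame}
A closed immersed surface, possibly disconnected, is \emph{tame} if:
\begin{enumerate}
\item its multiple points can be partitioned into finitely many closed sets, called \emph{colors}, on each of which $\iota$ is injective,
\item every component contains a simple point, and
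\item any two components are joined by a chain of components in which consecutive ones meet transversely at some point.
\end{enumerate}
\end{defi}

\begin{theo}\label{theo:tame}
Suppose that $(M^3,g)$ is closed, connected and has no non-zero Killing field. For every stationary varifold $V$ of unit mass there are tame minimal surfaces $\Sigma_j$ with $\area(\Sigma_j)\to\infty$ and $|\Sigma_j|/\area(\Sigma_j)\to V$.
\end{theo}

\begin{theo}\label{theo:desing}
Let $\Sigma$ be a tame minimal surface in a closed manifold $(M^3,g)$. Then there are metrics $g_j\to g$ in $C^\infty$ and connected, embedded, non-degenerate closed minimal surfaces $\Sigma_j\subset(M,g_j)$ with $|\Sigma_j|\to|\Sigma|$.
\end{theo}

To prove Theorem \ref{theo:tame} we approximate $V$ by many embedded spheres. These are not minimal, but their mean curvatures cancel on average. Where four of them nearly pass through one point, we join them by a tiny minimal surface with four catenoidal ends. This acts as a spring, and the springs together cancel the mean curvature. The spheres are numerous enough to supply many springs, yet sparse enough that no fifth sphere passes through a spring, and this makes the result tame. Tameness is what allows us, in Theorem \ref{theo:desing}, to remove the self-intersections one color at a time. Triple points then need no separate model.

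Several ingredients are borrowed. Desingularization by Scherk surfaces is due to Traizet \cite{Traizet} and Kapouleas \cite{K1}; the general theorem for a fixed metric described in \cite{K2} assumes that there are no triple points. Minimal surfaces with catenoidal ends were used as building blocks by Mazzeo--Pacard \cite{MP}. The linear estimate follows the compactness methods of \cite{AL,Simon}, the conservation law \eqref{eq:noether} is an instance of Whitham's averaging \cite{Whitham}, and the Baire argument follows \cite{IMN}.

Our surfaces do not come from min-max theory, and we say nothing about the surfaces realizing the $p$-widths. We also leave open whether Theorem \ref{theo:main} holds for every metric, or in higher dimensions.

\section{Proof of Theorem \ref{theo:tame}}

The sign of the mean curvature $H$ is chosen so that $H\approx\Delta u$ for the graph of a small function $u$.

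\subsection{Joining four sheets}

On a surface with catenoidal ends, $C^{j,1/2}_a$ denotes the weighted H\"older space of functions that are $O(|x|^a)$, with the corresponding scale-invariant bounds on derivatives.

\begin{lemm}\label{lemm:fournoid}
There is a smooth family of complete minimal immersions $T_\nu$ of the four-punctured sphere into $\RR^3$, with $\nu=(\nu_1,\dots,\nu_4)$ ranging over an open subset of $(S^2)^4$, such that:
\begin{enumerate}
\item any three $\nu_i$ are independent, and the $i$-th end is the graph over an exterior domain in $\nu_i^\perp$ of $\alpha_i\log|x|+\beta_i+O(|x|^{-1})$, where $\alpha_i>0$ and $\beta_i$ are smooth in $\nu$ and $\sum\alpha_i\nu_i=0$;
\item the Jacobi operator $C^{2,1/2}_{1/2}\to C^{0,1/2}_{-3/2}$ has a bounded right inverse, depending continuously on $\nu$;
\item four meridians cut the domain into four closed lunes, one for each end, so that the immersion is injective on each lune and the meridians consist of simple points.
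\end{enumerate}
\end{lemm}

\begin{proof}
We start from the Jorge--Meeks surface \cite{JM}
\[
T=\operatorname{Re}\int\big(1-z^6,\ i(1+z^6),\ 2z^3\big)\frac{dz}{(1-z^4)^2},
\]
whose ends point in the directions $\pm e_1,\pm e_2$. We first check (3) for the meridians $\arg z\in\frac\pi4+\frac\pi2\ZZ$. After a translation, $x_3=\frac14\operatorname{Re}\frac{1+z^4}{1-z^4}$. This is positive on the unit disc, and the rest of $T$ is the mirror image in $\{x_3=0\}$. On the disc, $F=x_1-ix_2$ is a local diffeomorphism with $F(0)=0$, and it commutes with $z\mapsto iz$ and $z\mapsto\bar z$.

Consider the sector $0\le\arg z\le\pi/4$. Its real side is mapped onto $[0,\infty)$. Its other side is mapped onto the segment $[0,R_0e^{i\pi/4}]$, where $R_0=\int_0^1(1-t^6)(1+t^4)^{-2}dt\ge 3/14$. On the arc,
\[
dF=-\frac{ie^{-3i\theta}}{2\sin^2 2\theta}\,d\theta .
\]
As $\theta$ decreases from $\pi/4$ to $0$, $\operatorname{Re}F$ increases, and $\operatorname{Im}F$ drops by at most $\pi/(18\sqrt2)<R_0/\sqrt2$. So the boundary is mapped injectively onto the boundary of a region $\Omega$ in the first quadrant. Also $\operatorname{Re}F\to+\infty$ as $z\to1$. By degree theory, $F$ maps the sector bijectively onto $\overline\Omega$. Of the eight symmetric copies of $\overline\Omega$, only two meet the open first quadrant, and they are exchanged by the reflection fixing the meridian. Moreover $\overline\Omega$ meets its conjugate only along the real axis. This proves (3) for $T$. The property persists for immersions that are $C^1$-close on a large compact set and whose ends are graphs outside it.

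The Jacobi operator in (2) is Fredholm, because its indicial roots are integers. Its cokernel consists of the Jacobi fields that are $O(|x|^{-1/2})$; see \cite{LM}. The Gauss map of $T$ is $z^3$, so bounded Jacobi fields are eigenfunctions with eigenvalue $2$ on the threefold branched cover of $S^2$. The eigenvalues there are $m(m+1)$ with $m=|j|/3+i$, $j\in\ZZ$, $i\in\ZZ_{\ge0}$. Hence the bounded Jacobi fields are the three translations, and the cokernel is spanned by $e_3^\perp$.

Tilt the ends of $T$ to the directions $(\pm\cos t,0,\sin t)$ and $(0,\pm\cos t,-\sin t)$, interpolating on a compact set. This can be done invariantly under the rotation by $\pi/2$ about $e_3$ followed by $x_3\mapsto-x_3$. That symmetry reverses $e_3^\perp$, so the implicit function theorem corrects the tilted surface to a minimal one, $T'$, by a graph in $C^{2,1/2}_{1/2}$. On the ends $|A|^2=O(|x|^{-4})$, so the supremum of a bounded Jacobi field is controlled on a fixed compact set. The dimension of the space of such fields is therefore upper semicontinuous, and for small $t\ne0$ those of $T'$ are the translations. None of them decays at all four ends. This gives (2) for $T'$. Now tilt the ends of $T'$ arbitrarily and apply the implicit function theorem again. The expansion in (1) is the usual one for exterior minimal graphs of sublinear growth, and $\sum\alpha_i\nu_i=0$ is the flux identity.
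\end{proof}

Fix $\theta_0>0$ and open balls $U_i\subset S^2$ of radius $4\theta_0$ whose product is compactly contained in this open set. Four planes in a Euclidean $3$-space are \emph{admissible} if, after ordering them, choosing unit normals, and applying a linear isometry, their normals lie in $U_1\times\dots\times U_4$.

Fix a smooth radial $\phi\ge0$ on $\RR^2$, supported in $\{\frac12<|x|<1\}$, with $\int\phi=2\pi$, and put $\phi_s(x)=s^{-2}\phi(x/s)$. Let $\Gamma$ be the compactly supported solution of $\Delta\Gamma=2\pi\delta_0-\phi$. Then $\Gamma=\log|x|-c_0$ for $|x|\le\frac12$. In the next lemma, $|u|_j$ is the $C^{j,1/2}$ norm of $u(s\,\cdot)$.

\begin{lemm}\label{lemm:insert}
Let $\kappa,\delta$ be small, $\nu\in\prod U_i$, and $\alpha_i=\alpha_i(\nu)$. Let $\hat g$ be a metric on $B_{10s}\subset\RR^3$ with $|\hat g_{ab}-\delta_{ab}|_3\le\delta$. Let $S_i$ be the graph of $u_i$ over the disc of radius $5s$ in $\nu_i^\perp$, with $|u_i|_2\le b\le\kappa s$. Then there are a number $\tau=O(b)$, functions $E_i$ on $S_i$ supported in $B_{2s}$, and an immersed surface $S'$, such that:
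\begin{enumerate}
\item $S'$ agrees with $\bigsqcup S_i$ outside $B_{2s}$ and has area $O(s^2)$ inside. If $\tau=0$, then $S'=\bigsqcup S_i$. Otherwise $S'$ has property (3) of Lemma \ref{lemm:fournoid}.
\item $\sum\alpha_iu_i(0)=\tau\big(|\alpha|^2\log(s/|\tau|)+c_1\big)+O(\kappa b)$, where $c_1=c_1(\nu)$ is bounded.
\item $s^2|E_i+\tau\alpha_i\phi_s|_0\le C(\kappa b+\delta s)$.
\item In $B_{2s}$ we have $|H_{S'}|\le\max_i\sup|H_{S_i}+E_i|$, with respect to $\hat g$.
\end{enumerate}
Moreover $\tau$, $E_i\in C^0$ and $|S'|$ depend continuously on $\hat g$ and on $u_i\in C^2$.
\end{lemm}

\begin{proof}
For $c$ near $0$, let $c+d_i(c)\nu_i'(c)$ be the point of $S_i$ nearest to $c$, where $\nu'_i=\nu_i+O(\kappa)$ is the Euclidean unit normal there. Write $\alpha_i',\beta_i'$ for the constants of $T_{\nu'}$. We choose $(c,\tau)$ so that
\begin{equation}\label{eq:heights}
d_i(c)=\tau\big[\alpha_i'\big(\log(s/|\tau|)+c_0\big)+\beta_i'\big],\qquad i=1,\dots,4 .
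\end{equation}
In the unknowns $c$ and $\sigma=\tau\log(s/|\tau|)$, this is a $C^1$-small perturbation of the system $u_i(0)-\langle c,\nu_i\rangle=\sigma\alpha_i$. That system is invertible because $\sum\alpha_i\nu_i=0$. So there is a unique solution with $|c|+|\sigma|\le Cb$. Multiplying \eqref{eq:heights} by $\alpha_i$ and summing gives (2). If $\tau=0$ we put $E_i=0$.

Suppose $\tau\neq0$. Over $c+\nu_i'^\perp$, the sheet $S_i$ is the graph of $d_i+h_i$, where $h_i(0)=0$, $\nabla h_i(0)=0$ and $|h_i|_2\le C\kappa s$. Rescale by $1/|\tau|$ and put $R=s/|\tau|$. Truncate the rescaled surface $c+\tau T_{\nu'}$ at $|x|=R$. Let $\xi_i$ be fixed cutoffs with disjoint supports, equal to $1$ far out on the $i$-th end. Add $\xi_ih_i$ to the height of the $i$-th end. Then take the graph of a function $v$ in a fixed transverse direction, which is $\pm\nu_i'$ on the ends. We solve
\[
\mathcal G(v):=H-\sum\xi_iH_{S_i}=0,
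\]
comparing points of the $i$-th end and of $S_i$ that have the same $x$.

On the $i$-th end the two height functions differ by $U+v$, where $|U|\le C\log(2R/|x|)$ and $|\nabla^jU|\le C|x|^{-j}$. Also $|\nabla^2h_i|\le C\kappa/R$. Since $T_{\nu'}$ is minimal, the formula for the mean curvature of a graph gives
\[
|\mathcal G(0)|\le C\big(\kappa R^{-1}(1+|x|)^{-1}+\delta(1+|x|)^{-2}\big),
\]
with the corresponding H\"older bound. So $\mathcal G(0)$ has norm $O(\kappa R^{-1/2}+\delta)$ in $C^{0,1/2}_{-3/2}$. The operator $D\mathcal G(v)$ differs from the linearized operator of $T_{\nu'}$ by $O(\kappa+\delta+\|v\|)$ in norm. We extend functions beyond $|x|=R$ by a rescaled fixed extension operator and apply the right inverse of Lemma \ref{lemm:fournoid}. The contraction principle gives a solution $v$ of norm $O(\kappa R^{-1/2}+\delta)$ in $C^{2,1/2}_{1/2}$.

Return to the original scale. By \eqref{eq:heights}, on $s/2\le|x|\le s$ the height of this surface above $S_i$ is
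\[
\tau\alpha_i'\big(\log(|x|/s)-c_0\big)+r_i,\qquad |r_i|_2\le C(\kappa|\tau|+\delta s).
\]
Replace the first term by $\tau\alpha'_i\Gamma(x/s)$ and cut off $r_i$ in this annulus. This defines $S'$. Put $E_i=H_{S'}-H_{S_i}$ on the annulus and $E_i=0$ elsewhere. Then (1), (3) and (4) follow. Continuity follows from uniqueness in the contraction principle when $\tau\ne0$. It holds at $\tau=0$ because $|r_i|_2=O((s|\tau|)^{1/2})$.
\end{proof}

\subsection{Foliated varifolds}

The second variation of the mass of $(\exp tY)_\#V$ is $\cB_V(Y,Y)=\int b_P(Y,Y)\,dV$, where, for an orthonormal basis $e_i$ of $P$,
\[
\begin{split}
b_P(Y,Y)={}&\sum_i|(\nabla_iY)^\perp|^2+(\Div_PY)^2\\
&-\sum_{i,j}\langle\nabla_iY,e_j\rangle\langle\nabla_jY,e_i\rangle-\sum_i\langle R(Y,e_i)e_i,Y\rangle .
\end{split}
\]
The symbol of $\cB_V$ is the fiber integral of $|\pi_P\xi|^2|Y^\perp|^2$, where $\pi_P$ is the projection to $P$. It is elliptic if $V$ has a smooth positive density, and also for the varifolds in Lemma \ref{lemm:foliated} below. We call $V$ \emph{non-degenerate} if $\cB_V$ has trivial kernel. From now on $g$ has no Killing fields.

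\begin{lemm}\label{lemm:smooth}
Every stationary varifold is a limit of non-degenerate stationary varifolds with smooth positive density on $G$.
\end{lemm}

\begin{proof}
The \emph{stress} of a varifold is the push-forward of $\pi_P\,dV$ to $M$. Stationarity says that it is divergence-free. Let $\rho_t(x,y)$ be a radial mollifier at scale $t$. Define $V_t$ by moving $(x,P)$ to $y$ by parallel transport, with weight $\rho_t(x,y)\,dy$. Its stress $T_t$ is smooth. For $a\in T_yM$, let $X(x)$ be $\rho_t(x,y)$ times the transport of $a$ to $x$. The gradients of $\dist(x,y)$ in $x$ and in $y$ are opposite under transport, and the covariant derivatives of the transport are $O(t)$. Hence
\[
\langle\Div T_t(y),a\rangle=-\int\Div_PX\,dV+O\big(t^{-2}\|V\|(B_t(y))\,|a|\big).
\]
The first term vanishes. The second is bounded, by the monotonicity formula, and is $O(t)$ in $L^1$. So $\Div T_t\to0$ in $L^4$. Smoothing in the fibers by a rotation-invariant kernel changes the stress to $(1-c)T_t+\frac c3(\tr T_t)g$, with $c$ as small as we like. We may thus assume that $V_t$ has a smooth density.

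Solve $\Div\mathcal L_Wg=\Div T_t$. Then $\mathcal L_Wg\to0$ in $W^{1,4}\subset C^0$. Every symmetric tensor is the stress of a unique signed density that is a quadratic form in the unit normal $\nu$. Subtract the density corresponding to $\mathcal L_Wg$, and add a small constant. The result is stationary, smooth and positive.

Suppose that this varifold has a non-zero field $Y$ in the kernel of its second variation. It is enough to find a smooth signed stationary density $V'$ with $\cB_{V'}(Y,Y)\ne0$. Adding a small multiple of $V'$ then lowers the dimension of the kernel, and we repeat.

The part of $b_P(Y,Y)$ that is quartic in $\nu$ is $-\langle\nabla_\nu Y,\nu\rangle^2$. Let $V'$ be its projection to the spherical harmonics of degree four in each fiber. This has zero stress, and $\cB_{V'}(Y,Y)$ is its squared $L^2$ norm. If $V'=0$, then the irreducible polynomial $|\nu|^2$ divides $\langle\nabla_\nu Y,\nu\rangle$, so $Y$ is conformal. In that case take $V'$ uniform. The flow of $Y$ pulls $g$ back to $e^{2u_t}g$, and $\int e^{3u_t}$ is constant. So the second derivative of $\int e^{2u_t}$ at $t=0$ is $-2\int\dot u_0^2$. This is non-zero because $Y$ is not Killing.
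\end{proof}

\begin{lemm}\label{lemm:foliated}
Every stationary varifold is a limit of non-degenerate stationary varifolds
\begin{equation}\label{eq:foliated}
V=\sum_{k}\int|\{\psi_k=t\}|\,\omega_k(t)\,dt .
\end{equation}
Here the sum is finite, $\psi_k$ is the second coordinate on an embedded $S^2\times[1,2]$ contained in a small convex ball, and $0\le\omega_k\in C_c^\infty(1,2)$. Moreover:
\begin{enumerate}
\item for $k\ne l$, the critical points of $\psi_l$ on any leaf of $\psi_k$ are non-degenerate;
\item there is $c_*>0$ such that, at every point, the unit normals of the families with $\omega_k(\psi_k)>3c_*$ are $\theta_0$-dense in the unit sphere.
\end{enumerate}
\end{lemm}

\begin{proof}
Start from a varifold $V_0$ given by Lemma \ref{lemm:smooth}. In each approximation below, the fiber integrals of smooth functions on $G$ converge in $C^\infty(M)$. By a partition of unity we can work in coordinate charts, and we can use Euclidean area there, since it differs from $g$-area by a smooth factor on $G$.

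First approximate $V_0$ by a finite sum $\sum\theta_i(x)\,dx\otimes\delta_{P_i}$ with $0\le\theta_i\in C_c^\infty$. Replace $\delta_{P_i}$ by the distribution of the tangent planes of a thin ellipsoid $E_i$ centered at $0$. Then replace the $i$-th term by
\[
\iint\theta_i(y)\,\omega(t)\,\frac{|y+t\rho_iE_i|}{\area(t\rho_iE_i)}\,dt\,dy ,
\]
where $\omega$ is a bump function on $(1,2)$ of integral one and $1\gg\rho_1\gg\rho_2\gg\cdots$. Finally, replace the $y$-integrals by fine Riemann sums. This gives a varifold $V_1$ of the form \eqref{eq:foliated} that satisfies (2) with $\theta_0/2$. Leaves with different $i$ have curvatures of very different sizes. Leaves with the same $i$ and different $y$ are affine images of round spheres with different centers. In both cases their tangencies are non-degenerate.

Stationarity of $(\exp Y)_\#V_1$ is a quasilinear system for $Y$. As a map $C^{2,1/2}\to C^{0,1/2}$ it is $C^1$-close to the system for $V_0$, which has a non-degenerate zero at $Y=0$. So it has a small non-degenerate zero $Y$, which is smooth by ellipticity. Take $V=(\exp Y)_\#V_1$.
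\end{proof}

\subsection{Leaves and pins}

Fix $V$ as in Lemma \ref{lemm:foliated}. For small $\eps>0$ put
\[
\eta=10^{-4},\qquad\lambda=\eps^{-\eta},\qquad N=\lambda\eps^{-1/3},\qquad s=\eps^{4/5},\qquad\kappa=\eps^{1/40}.
\]
\emph{For the rest of this section we use the metric $\eps^{-2}g$.} Constants do not depend on $\eps$. The \emph{level} of a leaf is the value of $y_k=\psi_k/\eps$. The leaves satisfy $|\nabla^jA|\le C\eps^{j+1}$. We normalize $V=\sum_k\int|\{y_k=y\}|\,\omega_k(\eps y)\,dy$, so that it has mass of order one over each unit ball.

Cover the support of each $\omega_k(\eps\,\cdot)$ by consecutive intervals of length $1/\lambda$, called \emph{bins}. In each bin draw $\lceil4(\max_k\sup\omega_k)N/\lambda\rceil$ independent uniform levels. The corresponding leaves are the \emph{candidates}. In bins on which $\omega_k>2c_*$, the first $\lfloor c_*N/\lambda\rfloor$ candidates are called \emph{anchors}.

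Two leaves are \emph{nearly tangent} if they have tangent planes at distance at most $\eps^{3/4}$ in $G$. By Lemma \ref{lemm:foliated}(1), the levels of the leaves nearly tangent to a given leaf form a set of measure at most
\begin{equation}\label{eq:neartangent}
C(\eps^{3/2}/\eps+\eps^{3/4})\le C\eps^{1/2}.
\end{equation}
A candidate is \emph{good} if it is not nearly tangent to any other. From each bin we \emph{select} the first few good candidates, so that at each endpoint $y$ of a bin the number of selected leaves of lower level in that family is $\lfloor N\int_0^y\omega_k(\eps y')\,dy'\rfloor$. This is possible by Lemma \ref{lemm:random}(1) below, and all good anchors are selected.

Let $\Sigma$ be the disjoint union of the selected leaves, and let $\mu$ be $N^{-1}$ times its area measure. On Lipschitz functions supported over a unit ball, $\mu$ and $V$ differ by $O(1/\lambda)$. Furthermore,
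\begin{equation}\label{eq:firstvar}
\Big|\int\Div_PX\,d\mu\Big|\le C\eps\int_M\big(|\nabla X|+\eps|X|\big).
\end{equation}
To see this, write the first variation of a leaf as $-\int\langle\vec H,X\rangle$, subtract the first variation of $V$, which is zero, and integrate by parts in the level.

An \emph{incidence} consists of a candidate $a$, of family $k$ and level $y_a$, and a point $x$ common to three anchors, such that $|y_k(x)-y_a|\le\eps$ and the four families have admissible tangent planes at $x$. It is \emph{clean} if its four leaves are selected and no other selected leaf meets $B_{30s}(x)$. Clean incidences within $20s$ of each other have the same four leaves, and we identify them. The resulting objects are the \emph{pins}. Each pin $e$ has a center $x_e$, and the balls $B_{10s}(x_e)$ are disjoint.

A \emph{box} consists of four families $k,l_1,l_2,l_3$ and a coordinate box $Q$ for $(y_{l_1},y_{l_2},y_{l_3})$ on which they are admissible. We require the sides of $Q$ to have length at most one and to be unions of bins containing anchors. For an anchor $b$ of one of the families $l_j$, let $m(y,b)$ count the points of $Q$ that lie on $b$ and on anchors of the other two families and satisfy $|y_k-y|\le\eps$. Let $\bar m(y,b)$ be its expectation given the level of $b$. Let $D(y)$ be the sum of $m(y,b)$ over the anchors of family $l_1$, and $\bar D(y)=\EE D(y)$.

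\begin{lemm}\label{lemm:random}
With probability tending to one as $\eps\to0$:
\begin{enumerate}
\item in each bin, all but $o(N/\lambda)$ candidates are good;
\item each candidate takes part in at most $C\lambda$ incidences in any ball of radius $1/\lambda$;
\item for each selected leaf $a$, at most $\lambda$ incidences $(a,x)$ in any unit ball are not clean;
\item for each box, $|D(y_a)-\bar D(y_a)|\le\lambda^2$ for all candidates $a$ of family $k$, and the matrix $\big(m(y_a,b)-\bar m(y_a,b)\big)_{a,b}$ has operator norm at most $C\lambda^2$.
\end{enumerate}
\end{lemm}

\begin{proof}
We use a simple form of the Kim--Vu inequality \cite{KV}. Let $T=\sum_If_I$ be a sum over tuples $I$ of at most four distinct candidates, where $f_I\in[0,1]$ depends only on their levels. Suppose that, whenever some entries of the tuple (at least one) and their levels are fixed, the expected sum over the other entries is at most $K$, where $K\geq1$. Then, outside an event of probability $O(\eps^p)$ for every $p$,
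\begin{equation}\label{eq:conc}
|T-\EE T|\le\lambda^{1/4}\sqrt{K(K+\EE T)} .
\end{equation}
Indeed, expand the $2q$-th central moment. A term vanishes unless each of its tuples meets another. Express each $\EE f_I$ through fresh independent variables and take absolute values. Order the tuples so that all but at most $q$ of them meet an earlier one, and sum from the last to the first. The moment is at most $C_q(K(K+\EE T))^q$, and Markov's inequality gives \eqref{eq:conc}. We apply it only $\eps^{-C}$ times. Note that $N^3\eps=\lambda^3$, while $N^2\eps$, $N\eps^{1/2}$ and $Ns$ are smaller than $\lambda^{-3}$.

For (1), count nearly tangent pairs with first entry in the bin. By \eqref{eq:neartangent}, $K=C$ and $\EE T=o(N/\lambda)$.

For (2), condition on the given candidate and count the triples completing it to an incidence. The mean is at most $C(N/\lambda)^2N\eps=C\lambda$, and $K=C$. In the same way, $|D(y_a)-\bar D(y_a)|\le\lambda^2$. Using a grid of levels of mesh $\eps$ and slightly wider windows, we also get
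\begin{equation}\label{eq:rows}
m(y,b)\le C\lambda^{1/4},\qquad D(y)\le C\lambda^3\qquad\text{for all }y.
\end{equation}

For (3), condition on $a$. If an incidence with anchors $b,c,d$ is not clean, there are two possibilities. The first is that an anchor, say $b$, is nearly tangent to a candidate $f\neq a$. By \eqref{eq:neartangent}, the number of such tuples $(b,c,d,f)$ has mean at most $C\lambda^3N\eps^{1/2}$, and $K=C$. The same holds for the triples in which $f\in\{c,d\}$. The second is that a fifth candidate $f$, not nearly tangent to $a$, meets $B_{30s}(x)$. The number of these tuples has mean at most $C\lambda^3Ns$. If only $f$ is fixed, then $x$ is confined to a strip of width $Cs\eps^{-3/4}=C\eps^{1/20}$ on $a$, so the conditional mean is at most $C\lambda^3\eps^{1/20}$. If an anchor is fixed, it is at most $C$. Thus again $K=C$, and \eqref{eq:conc} gives (3).

It remains to bound the matrix. Consider the columns from one family $l_j$, put $\tilde m=m-\bar m$, and condition on the anchors of the families $l_1,l_2,l_3$. The rows $\tilde m(y_a,\cdot)$ are then independent. By \eqref{eq:rows} their squared lengths are at most $C\lambda^{13/4}$. The sum of their second-moment matrices has entries
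\[
\Xi_{bb'}=N'\int\tilde m(y,b)\,\tilde m(y,b')\,dy,
\]
where $N'=O(N)$ is the number of candidates per unit of level. The diagonal entries are at most $C\lambda^{1/4}N^3\eps$.

For $b\ne b'$, consider $(2\eps)^{-1}\int m(y,b)m(y,b')\,dy$. It is a sum over quadruples of anchors of the other two families, with mean at most $CN^4\eps$ and $K=CN^3\eps$. The terms with a repeated anchor contribute $O(\lambda^4)$. So, by \eqref{eq:conc},
\[
N'\int m(y,b)\,m(y,b')\,dy=N'\int\bar m(y,b)\,\bar m(y,b')\,dy+O(\lambda^7N^{-3/2}).
\]
The same holds for $N'\int m(y,b)\bar m(y,b')\,dy$, which is a sum over pairs of terms of size $O(\lambda^6N^{-3})$; there we use \eqref{eq:conc} with $K=CN$. Hence $\Xi_{bb'}=O(\lambda^7N^{-3/2})$, and $\|\Xi\|\le C\lambda^{13/4}$.

The matrix Chernoff bound \cite{Tropp} says the following. If independent positive semidefinite $n\times n$ matrices have norm at most $L$, and the mean of their sum has norm at most $L$, then the sum has norm greater than $t\ge6L$ with probability at most $n2^{-t/L}$. We take $L=C\lambda^{13/4}$ and $t=\lambda^4$.
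\end{proof}

Fix such an outcome for each small $\eps$. For a pin $e$, let $p_1,\dots,p_4$ be the points of its leaves nearest to $x_e$. Order and orient the leaves as in the definition of admissibility, with unit normal fields $\nu_i$. Let $\alpha_i$ be the constants of Lemma \ref{lemm:fournoid} for the normals at the $p_i$, read in normal coordinates at $x_e$. Let $\phi_{e,i}$ be the function on the $i$-th leaf whose product with the area form is $\phi_s(x)\,dx$, in an isothermal coordinate normalized at $p_i$. For a normal field $w$ on $\Sigma$ put
\[
[w]_e=\sum_i\alpha_i\langle w,\nu_i\rangle(p_i),\qquad\Phi_e=\sum_i\alpha_i\phi_{e,i}\nu_i,\qquad(w,\Phi_e)=\int_\Sigma\langle w,\Phi_e\rangle,
\]
where the last integral is with respect to area.

Consider now a sequence $\eps\to0$ and a sequence of base points. In normal coordinates, after passing to a subsequence, the families near the base points become families of parallel planes with normals $\nu_k$, and $V$ converges to a translation-invariant varifold $V_\infty$ on $\RR^3$. The next lemma says that the pins force all the leaves to move together.

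\begin{lemm}\label{lemm:compact}
Suppose that normal fields $w$ satisfy, on every unit ball $B\subset M$,
\[
\int_B(|w|^2+|\nabla w|^2)\,d\mu\le C,\qquad N^{-1}\sum_{x_e\in B}(w,\Phi_e)^2\le\lambda .
\]
Then there are a subsequence and a field $W\in L^2_{loc}(\RR^3;\RR^3)$ such that
\[
\int\chi|w-X^\perp|^2d\mu\to\int\chi|(W-X)^\perp|^2dV_\infty
\]
for every continuous vector field $X$ and every $\chi\in C_c(\RR^3)$.
\end{lemm}

\begin{proof}
Call a family \emph{heavy} if the limit of $\omega_k$ at the base points exceeds $3c_*$. Take a family $k$ and three heavy families $l_j$ whose limiting planes are admissible. Let $\alpha_0\nu_k+\sum\alpha_j\nu_{l_j}=0$ be their linear relation, and regard $w$ as a function on each family. Fix a small $\rho$ and a box $Q$ with sides $\rho+o(1)$. Let $B$ be a concentric ball of radius $C\rho$. For a selected leaf $a$ of these families that meets $Q$, let $v_a$ be the mean of $w$ on $a\cap B$. Put $v_a=0$ for the other candidates.

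Let $D'$ be the disc of radius $1/\lambda$ about a pin on $a$. The $\phi_{e,i}$-average of $w$ differs from $v_a$ by an amount whose square is at most
\[
C\log(1/\eps)\int_{D'}|\nabla w|^2+C\lambda^2\int_{D'}|w-v_a|^2 .
\]
By Lemma \ref{lemm:random}(2), these discs overlap at most $C\lambda$ times. We sum over the clean incidences $(a;b_1,b_2,b_3)$ in $Q$ for which $a$ meets the concentric half box $\frac12Q$. The Poincar\'e inequality on each leaf gives
\begin{equation}\label{eq:gaps}
\frac1{N\lambda^3}\sum\Big|\alpha_0v_a+\sum_j\alpha_jv_{b_j}\Big|^2\le C\rho^2\int_B|\nabla w|^2d\mu+o(1).
\end{equation}
For these leaves $\bar D(y_a)$ is comparable to $\lambda^3\rho^2$. Put
\[
P_jv(y)=\bar D(y)^{-1}\sum_{b\text{ of family }l_j}\bar m(y,b)\,v_b .
\]
Add up the expressions in \eqref{eq:gaps} belonging to a fixed $a$ and use the Cauchy--Schwarz inequality. The unclean incidences form a matrix with row sums $O(\lambda)$ and column sums $O(\lambda^3)$, hence with norm $O(\lambda^2)$. So Lemma \ref{lemm:random}(4) yields
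\begin{equation}\label{eq:mixing}
\frac{\rho^2}N\sum_a\Big|\alpha_0v_a+\sum_j\alpha_jP_jv(y_a)\Big|^2\le C\rho^2\int_B|\nabla w|^2d\mu+o(1),
\end{equation}
where $a$ runs over the selected leaves of family $k$ that meet $\frac12Q$.

The functions $N\lambda^{-3}\bar m(y,b)$ converge uniformly to a multiple of the length of the segment cut out of the limiting box by the two planes. Hence the $P_jv$ are bounded and have uniformly convergent subsequences with continuous limits. They are averages of the $v_b$, with weights $O(1/(N\rho))$ whose sum tends to one.

Cover a compact set by half boxes, with bounded overlap. By \eqref{eq:mixing}, on family $k$ the field $w$ is within $C\rho+o(1)$ in $L^2(\mu)$ of a fixed bounded piecewise continuous function, along a subsequence. Every family can play the role of $k$, by Lemma \ref{lemm:foliated}(2), and $\rho$ is arbitrary. So, by a diagonal argument, $w$ converges strongly to some $w_k\in L^2_{loc}(\RR^3)$ on each family of positive limiting density, and tends to zero in $L^2_{loc}(\mu)$ on the others. Passing to the limit in \eqref{eq:mixing} and then letting $\rho\to0$, we find $\alpha_0w_k+\sum\alpha_jw_{l_j}=0$ almost everywhere.

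For a rotation $O$, choose a heavy normal in each $OU_i$. By the relation just proved, there is a unique $W_O$ with $w_k=\langle W_O,\nu_k\rangle$ for these four families. Exchanging one family at a time, we see that this identity holds whenever $\nu_k\in\bigcup_i OU_i$. Thus $W_O$ is locally constant in $O$, hence constant, and we take $W=W_O$.
\end{proof}

\subsection{The linear problem}

We move $\Sigma$ by a normal graph $w$ followed by an ambient diffeomorphism $\exp Y$. The field $Y$ may be much larger than $w$, but its derivatives are small.

Choose a maximal $1$-separated set $\{x_i\}\subset M$. Choose a partition of unity $\chi_i$ supported in $B_2(x_i)$ and equal to one on $B_{1/4}(x_i)$, and bump functions $\zeta_i$ supported in $B_{1/4}(x_i)$ and equal to one on $B_{1/8}(x_i)$, all with uniform bounds. For $a\in T_{x_i}M$ let $\bar a$ be its radially parallel extension. Put
\[
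\cY=\Big\{\sum\chi_i\bar a_i\Big\},\qquad\cZ=\Big\{\sum\zeta_i\bar z_i\Big\}.
\]
Let $\gamma=1-\eta/2$ and $\|Y\|=\eps^\gamma\sup|Y|+[Y]_\gamma$, where the H\"older seminorm is taken over distances up to half the injectivity radius. For $Y\in\cY$ and $j\ge1$ we have $\eps|Y|+|\nabla^jY|\le C_j\|Y\|$. For a linear functional $F$ on $\cY$, let $\|F\|$ be the norm dual to
\[
\|X\|_{\mathrm{I}}=\sum_i\big(\|\nabla X\|_{C^2(B_2(x_i))}+\eps\|X\|_{C^0(B_2(x_i))}\big).
\]
We also use $\|X\|_{\mathrm{II}}=\sum_i\|X\|_{C^2(B_2(x_i))}$.

On $\Sigma$, let $d$ be the minimum of $1$ and of $s$ plus the intrinsic distance to the points $p_i$ of the pins. For $p\in\Sigma$, take the following suprema over the intrinsic unit disc about $p$, with H\"older seminorms on discs of radius $d/2$:
\[
\begin{split}
\|w\|_2(p)&=\sup\big(|w|+d|\nabla w|+d^2|\nabla^2w|+d^{5/2}[\nabla^2w]_{1/2}\big),\\
\|f\|_0(p)&=\sup\big(d^2|f|+d^{5/2}[f]_{1/2}\big).
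\end{split}
\]
Let $\|\cdot\|_{ul}$ be the supremum of the $L^2(\mu)$ norms over unit balls of $M$, and let $\|w\|_2$ and $\|f\|_0$ be the $\|\cdot\|_{ul}$ norms of these two functions of $p$. Then
\begin{equation}\label{eq:sup}
\|w\|_2(p)\le CN^{1/2}\|w\|_2 .
\end{equation}
A unit disc contains at most $C\lambda^3$ pins. Hence, on such a disc,
\begin{equation}\label{eq:weights}
\int d^{-2}|v|\le\lambda^4\|v\|_{H^1},\qquad\sup_p\int d^{-2}\big(1+|\log\dist(p,\cdot)|\big)\le\lambda^4 .
\end{equation}

Write $\cS X=(\tr_P\nabla^2X)^\perp$ and $\cB_\mu=\int b_P\,d\mu$. Given numbers $K_e$, consider the following system for $(w,Y,Z)\in C^{2,1/2}\times\cY\times\cZ$:
\begin{align}
\Delta w+\cS Y-\sum_eK_e[w]_e\Phi_e&=f+Z^\perp,\label{eq:L1}\\
\cB_\mu(Y,X)-\int\langle w,\cS X\rangle\,d\mu&=F(X)&&\text{for all }X\in\cY,\label{eq:L2}\\
\int\langle w,Z'\rangle\,d\mu&=0&&\text{for all }Z'\in\cZ.\label{eq:L3}
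\end{align}

\begin{lemm}\label{lemm:linear}
For small $\eps$ and any $K_e\in[\log^{-2}(1/\eps),1]$, this system has a unique solution, and $\|w\|_2+\|Y\|\le\lambda^{10}(\|f\|_0+\|F\|)$.
\end{lemm}

\begin{proof}
The system is Fredholm of index zero, so it suffices to estimate its solutions. Put
\[
\cN=\|w\|_{ul}+\|Y\|+\sup|Z|,\qquad\cD=\lambda^4\|f\|_0+\|F\|,\qquad t_e=K_e[w]_e .
\]
Green's formula on the discs of radius $s$ gives, for a constant $c_2>0$,
\begin{equation}\label{eq:meanvalue}
(w,\Phi_e)=2\pi[w]_e+c_2|\alpha|^2t_e+O\Big(s^2\cN+\sum_i\|f\|_0(p_i)\Big).
\end{equation}
Multiply \eqref{eq:L1} by $\chi^2w$, where $\chi$ is a unit-scale cutoff that is constant on each $B_{3s}(x_e)$. Using \eqref{eq:weights} and \eqref{eq:meanvalue}, we get, on every unit ball $B$,
\begin{equation}\label{eq:energy}
\int_B|\nabla w|^2d\mu+N^{-1}\sum_{x_e\in B}t_e^2/K_e\le C(\cN+\cD)^2 .
\end{equation}
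The Green function estimate in \eqref{eq:weights} and Schauder estimates on each leaf then give $\|w\|_2\le C\lambda^4(\cN+\cD)$. It remains to prove that $\cN\le\lambda\cD$. If this fails along a sequence $\eps\to0$, we may assume that $\cN=1$ and $\cD\le1/\lambda$.

Pair \eqref{eq:L1} with a vector field $X$ and integrate by parts on each leaf. Curvature terms are $O(\eps)$, and $(X,\Phi_e)=O(s\|X\|_{C^1})$ because $\sum\alpha_i\nu_i=0$. By \eqref{eq:energy} we obtain
\begin{equation}\label{eq:test}
\Big|\cB_\mu(Y,X)-\int\langle w,\cS X\rangle\,d\mu+\int\langle Z^\perp,X\rangle\,d\mu\Big|\le C\lambda^{-1}\|X\|_{\mathrm{II}} .
\end{equation}
Taking $X=\chi_i\bar z_i$ and comparing with \eqref{eq:L2} gives $\sup|Z|\le C/\lambda$.

Now let $X$ be supported in a ball of radius $CR$, with $|\nabla^jX|\le C_jR^{-j}$ and $1\le R\le C/\eps$. Put $X_1=\sum\chi_i\overline{X(x_i)}$. Then $\|X_1\|_{\mathrm I}+\|X-X_1\|_{\mathrm{II}}\le CR^2$. Apply \eqref{eq:L2} to $X_1$ and \eqref{eq:test} to $X-X_1$, and replace $\cB_\mu$ by $\cB_V$. This gives
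\begin{equation}\label{eq:scales}
\Big|\cB_V(Y,X)-\int\langle w,\cS X\rangle\,d\mu\Big|\le CR^2/\lambda .
\end{equation}
The operator of $\cB_V$ has first and zeroth order coefficients of sizes $O(\eps)$ and $O(\eps^2)$. So if $\eps R$ is small and $a$ is the value of $Y$ at the center of the ball, then
\begin{equation}\label{eq:parallel}
|\cB_V(\bar a,X)|\le C\eps^{2-\gamma}R^3=C(\eps R)^{2-\gamma}R^{1+\gamma}.
\end{equation}
We will use the Liouville theorem: a solution of the constant-coefficient elliptic system of $\cB_{V_\infty}$ that grows at most like $|x|^\gamma$ in $L^2_{loc}$ is constant.

\emph{Unit scale.} Take base points among the $x_i$. By \eqref{eq:meanvalue} and \eqref{eq:energy}, Lemma \ref{lemm:compact} applies and gives a limit $W$, bounded in $L^2$ on unit balls. Also $Y-\bar a$ subconverges smoothly to a field $Y_\infty$ with $Y_\infty(0)=0$ and growth at most $|x|^\gamma$. By \eqref{eq:scales}, \eqref{eq:parallel} and the Liouville theorem, $W+Y_\infty$ is a constant. On the support of each $\zeta_i$, the field $Y_\infty$ is constant, so $W$ is constant, and it vanishes there by \eqref{eq:L3}. Thus $Y_\infty$ has the same value at all the $x_i$. It follows that $Y_\infty=0$ and $W=0$. The base points were arbitrary, so $\|w\|_{ul}+\sup|\nabla Y|\to0$, and $\|Y\|\to1$.

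\emph{Larger scales.} If $R\to\infty$, then \eqref{eq:scales} gives
\[
|\cB_V(Y,X)|\le C(R+R^2/\lambda)=o(R^{1+\gamma}),
\]
because $R^{1-\gamma}\le C\lambda^{1/2}$. Take $R=1/\eps$. The fields $\eps^{\gamma-1}Y$ are bounded in $C^\gamma(M,g)$, and every uniform limit lies in the kernel of $\cB_V$. Since $V$ is non-degenerate, $\eps^\gamma\sup|Y|\to0$.

Hence there are pairs of points at which the H\"older quotient of $Y$ is at least $\frac12$. By what we have shown, their distances $R$ satisfy $R\to\infty$ and $\eps R\to0$. The fields $R^{-\gamma}(Y-\bar a)(R\,\cdot)$ subconverge to a non-constant field of growth at most $|x|^\gamma$. By \eqref{eq:parallel} it solves the limiting system. This contradicts the Liouville theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:tame}]
By Lemma \ref{lemm:foliated} it suffices to approximate the varifold $V$ fixed above. Put $\beta=\lambda^{11}\eps$ and
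\[
\mathcal K=\{(w,Y):\|w\|_2+\|Y\|\le\beta\}.
\]
This set is convex, and compact in $C^2\times\cY$. On it, \eqref{eq:sup} gives
\[
\|w\|_2(p)\le C\lambda^{12}\eps^{5/6}=o(\kappa s).
\]
Let $\hat g$ be the pull-back of the metric by $\exp Y$. Let $\cH(w,Y)$ be the $\hat g$-mean curvature of the graph of $w$, regarded as a normal field on $\Sigma$.

At each pin, apply Lemma \ref{lemm:insert} to the four sheets of this graph, in normal coordinates at $x_e$, with $\delta=\eps^{1/2}$ and $b=b_e:=C(\eps+\max_i\|w\|_2(p_i))$. We obtain numbers $\tau_e$, normal fields $E_e=\sum E_i\nu_i$ on $\Sigma$, and a closed immersed surface $\Sigma'$. Put
\[
K_e=\max\Big\{\log^{-2}(1/\eps),\ \big(|\alpha|^2\log(s/|\tau_e|)+c_1\big)^{-1}\Big\}.
\]
If the first term is the larger, then $|\tau_e|\log(s/|\tau_e|)\le\eps$. So Lemma \ref{lemm:insert}(2) gives, in all cases,
\begin{equation}\label{eq:spring}
\tau_e=K_e[w]_e+O(\kappa b_e+\eps).
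\end{equation}
Define
\begin{align*}
\cF(X)&=N^{-1}\tfrac{d}{dt}\big|_{t=0}\area\big(\exp(Y+tX)(\Sigma')\big),\\
f&=\Delta w+\cS Y-\sum_eK_e[w]_e\Phi_e-\cH(w,Y)-\sum_eE_e,\\
F(X)&=\cB_\mu(Y,X)-\int\langle w,\cS X\rangle\,d\mu-\cF(X).
\end{align*}

We estimate $f$ and $F$. The leaves have curvature $O(\eps)$, the slope of $w$ is at most $\kappa$, and the metric changes by its Lie derivative along $Y$ up to $O(\|Y\|^2)$. Therefore
\[
\|\cH(w,Y)-\Delta w-\cS Y\|_0\le C(\eps+\kappa\beta).
\]
By Lemma \ref{lemm:insert}(3) and \eqref{eq:spring}, the weighted norm of $E_e+K_e[w]_e\Phi_e$ is at most $C(\kappa b_e+\eps)$. Summing squares over the pins, we get $\|f\|_0\le C(\eps+\lambda^2\kappa\beta)\le C\eps$.

In the original metric $g$, the area integrand of $\exp Y$ is a smooth function of $P$ and of the $1$-jet of $Y$. Thus
\[
\cF(X)=N^{-1}\int_{\Sigma'}\big(\Div_PX+b_P(Y,X)\big)+O(\beta^2\|X\|_{\mathrm I}).
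\]
Replacing $\Sigma'$ by the graph of $w$ costs $O(\lambda^3s^2\|X\|_{\mathrm I})$. Now expand in $w$. The term of order zero is $\cB_\mu(Y,X)+O(\eps\|X\|_{\mathrm I})$, by \eqref{eq:firstvar}. After an integration by parts, the linear term coming from $\Div_PX$ is $-\int\langle w,\cS X\rangle\,d\mu+O(\eps\beta\|X\|_{\mathrm I})$. The rest is $O(\lambda^4\beta^2\|X\|_{\mathrm I})$, by \eqref{eq:weights}. Hence $\|F\|\le C\eps$.

Solve \eqref{eq:L1}--\eqref{eq:L3} with these $K_e$, $f$ and $F$. By Lemma \ref{lemm:linear}, this defines a map $\mathcal K\to\mathcal K$. It is continuous, by the continuity in Lemma \ref{lemm:insert} and the uniqueness in Lemma \ref{lemm:linear}. By Schauder's theorem it has a fixed point, and there
\[
\cH(w,Y)+\sum_eE_e=Z^\perp,\qquad\cF(X)=0\quad\text{for all }X\in\cY .
\]
So the $\hat g$-mean curvature of $\Sigma'$ is $Z^\perp$ outside the balls $B_{2s}(x_e)$. Inside them it is bounded by $\sup|Z|$, by Lemma \ref{lemm:insert}(4). Let $z_i$ be the largest coefficient of $Z$. Then
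\[
0=-\cF(\chi_i\bar z_i)=\int\zeta_i|\bar z_i^\perp|^2d\mu+o(|z_i|^2),
\]
and so $Z=0$. Thus $(\exp Y)(\Sigma')$ is minimal, and hence smooth. Its $g$-area is comparable to $N/\eps$. Its normalized varifold tends to that of $V$, since $\exp Y$ tends to the identity in $C^1(M,g)$.

Finally, we check that $\Sigma'$ is tame. At a pin with $\tau_e\ne0$, assign each of the four lunes to the leaf of its end. Each leaf, together with its lunes, is embedded. No fifth leaf enters $B_{2s}(x_e)$, because the pin is clean and $|w|\le\kappa s$. So the meridians consist of simple points of $\Sigma'$, and the leaves serve as colors. A component without a meridian would be a closed minimal surface in a small convex ball, which is impossible. Hence every component has a simple point. Every unit ball meets a leaf, and any two leaves meeting it are crossed at a definite angle by a third. These crossings persist in $\Sigma'$. As $M$ is connected, condition (3) of Definition \ref{defi:tame} follows.
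\end{proof}

\section{Proof of Theorem \ref{theo:desing}}

We return to the metric $g$, and the notation of the previous section is released. An immersion that is injective on a compact set is injective near it, and stays so under $C^1$-small perturbations. Hence colors extend to a neighborhood of the multiple points, and tameness with a given number of colors is a $C^1$-open condition. An immersed surface has \emph{normal crossings} if the normals of the sheets through any point are linearly independent. The following lemma is a case of a theorem of White \cite{White}, and we include the short proof.

\begin{lemm}\label{lemm:general}
Let $\Sigma$ be a tame minimal surface. After arbitrarily small smooth changes of $g$ and of the immersion, it is minimal, non-degenerate and has normal crossings.
\end{lemm}

\begin{proof}
Choose a disc of simple points in each component. A conformal factor $1+t\chi\dist(\cdot,\Sigma)^2$, with $\chi\ge0$ supported near these discs, keeps $\Sigma$ minimal. It adds a positive multiple of $t\int\chi|w|^2$ to the second variation. By unique continuation, $\Sigma$ is non-degenerate for small $t\ne0$.

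Conformal changes near the discs now move $\Sigma$ with velocity $L^{-1}f$, where $L$ is the Jacobi operator and $f$ is any normal field supported in the discs. These velocities take arbitrary values at any finite set of points. Otherwise a non-trivial combination of Green functions would vanish on the discs, contradicting unique continuation. The tuples of at most four distinct points with a common image form a compact set. So a finite-dimensional family of such changes makes the corresponding evaluation maps transverse to the diagonals, and Sard's theorem gives normal crossings.
\end{proof}

Suppose now that $\Sigma$ is a tame minimal surface with normal crossings, and let $\Gamma$ be the set where the images of the first two colors meet. Since each color is injective, $\Gamma$ is a disjoint union of \emph{simple} closed curves. A thin tube around $\Gamma$ meets $\Sigma$ in the two sheets through $\Gamma$ and in finitely many disjoint discs of other colors, which are transverse to $\Gamma$.

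\begin{lemm}\label{lemm:scherk}
Fix integers $k,m$. For $\ell=1/n$ with $n$ large, we can replace the two sheets in each component of the tube by a connected embedded surface, with normal injectivity radius at least $c\ell$, so that the resulting immersed surface $\Sigma_\ell$ has the following properties.
\begin{enumerate}
\item $|\Sigma_\ell|\to|\Sigma|$ and $|\nabla^jA|\le C_j\ell^{-1-j}$.
\item There are smooth metrics $g_\ell\to g$ in $C^k$ for which $\|H_{\Sigma_\ell}\|_{C^k}\le\ell^m$.
\item Every intrinsic disc of radius $\ell^2$ contains a point about which the ambient ball of radius $3\ell^6$ meets only one sheet of $\Sigma_\ell$.
\end{enumerate}
\end{lemm}

\begin{proof}
We may assume that $\Gamma$ is connected. Let $s$ be its arclength. Identify the tube with a neighborhood of the zero section in the normal bundle $E$ of $\Gamma$, by a map that is the identity to first order along $\Gamma$ and takes the two sheets to line subbundles.

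\emph{The model.} For $0<\theta<\pi/2$, Scherk's surface
\[
\cos^2\theta\cosh\frac{x_1}{\cos\theta}-\sin^2\theta\cosh\frac{x_2}{\sin\theta}=\cos x_3
\]
is connected, embedded and minimal. It has four wings, exponentially asymptotic to half-planes parallel to $x_2=\pm x_1\tan\theta$. The Gauss map is a diffeomorphism from its quotient by the period onto $S^2$ minus the four normals of these planes. For two given planes and a given period, such surfaces form a circle, on which translation along the axis acts transitively. So we get a principal circle bundle over $\Gamma$, and we fix a section of it.

Let $\varphi:\Gamma\to\RR/\ZZ$ have degree one and $p=\varphi'>0$. The section gives a Scherk surface $S_s\subset E_s\times\RR/\ZZ$ for the flat metric $dy^2+p^{-2}d\vartheta^2$. Let $\hat S=\bigcup_sS_s$. On each wing use orthonormal coordinates $y=(t,t')$ in which the original half-sheet is $\{t>0,\ t'=0\}$. Fix a line field tangent to the fibers and transverse to $\hat S$, equal to $\RR\partial_{t'}$ far out on the wings. For a section $u$ of it, write the graph of $u$ locally as $\{\Psi=0\}$. The surfaces we consider are
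\begin{equation}\label{eq:twoscale}
\big\{(\ell y,s):\Psi\big(y,s,n\varphi(s)\big)=0\big\}.
\end{equation}
Put $D=(\partial_y,\ p\,\partial_\vartheta+\ell\partial_s)$ and $\nu^i=g^{ij}D_j\Psi/|D\Psi|$, with the metric evaluated at $(\ell y,s)$. Up to sign, the mean curvature of \eqref{eq:twoscale} is $\ell^{-1}$ times the restriction of
\[
\cH(\ell,u)=g^{-1/2}D_i\big(g^{1/2}\nu^i\big),
\]
where $g^{1/2}$ is the volume density. We solve $\cH=0$ by a formal series $u=\sum_{j\ge1}\ell^ju_j$.

\emph{The formal solution.} Let $\mathcal A$ be the class of smooth sections on $\hat S$ that, on each wing, are the sum of a polynomial in $t$ with coefficients depending on $s$, and a term decaying exponentially with all its derivatives. The coefficient of $\ell^j$ in $\cH$ is $L_su_j+f_j$. Here $L_s$ is the linearized mean curvature operator of $S_s$, and $f_j\in\mathcal A$ is determined by $u_1,\dots,u_{j-1}\in\mathcal A$.

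Let $\nu_3$ be the axial component of the normal of $S_s$; it decays exponentially. The equation $L_su=f$ can be solved in $\mathcal A$ whenever $\int_{S_s}f\nu_3=0$ for all $s$. Indeed, after subtracting polynomial solutions on the wings we may assume that $f$ decays. The Gauss map turns the operator into $\Delta+2$ on $S^2$. Allowing linear growth on the wings amounts to adding point masses at the four punctures, and these can be chosen to meet the two remaining orthogonality conditions. Local linear solution operators are patched by a partition of unity in $s$.

Fix a compactly supported $\zeta$ with $\int_{S_s}\zeta\nu_3=1$. For every $\varphi$ we thus obtain $u_j\in\mathcal A$ with $\cH=\beta\zeta$, where $\beta=\sum_{j\ge1}\ell^j\beta_j(s)$. At a given $s$, each coefficient depends smoothly on finitely many derivatives of $p$ at $s$.

We choose $p$ so that $\beta=0$. Since $D_i\Psi\,\partial_\vartheta\nu^i=0$,
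\[
D_i\big(g^{1/2}\nu^i\delta(\Psi)\Psi_\vartheta\big)=g^{1/2}\cH\,\delta(\Psi)\Psi_\vartheta+\partial_\vartheta\big(g^{1/2}\delta(\Psi)|D\Psi|\big).
\]
Integrate in $(y,\vartheta)$. Every coefficient converges because $\Psi_\vartheta$ decays exponentially, and we get the identity of formal series
\begin{equation}\label{eq:noether}
\ell J'(s)=\beta(s)\big(1+O(\ell)\big),\qquad J=\int g^{1/2}\nu^s\,\delta(\Psi)\Psi_\vartheta\,dy\,d\vartheta .
\end{equation}
The leading term of $J$ is $\int_{S_s}\nu_3^2=c(s)p^{-2}$, where $c(s)>0$ depends only on the angle between the sheets. We look for $p=\sum\ell^jp_j$ making $J$ constant in $s$. Take $p_0$ proportional to $\sqrt c$, with $\int p_0=1$. At order $j\geq1$ the condition is that $-2c\,p_0^{-3}p_j$ plus a known function be constant, and we choose the constant so that $\int p_j=0$. By \eqref{eq:noether}, $\beta=0$.

\emph{The wings.} Let $P_j(t,s)$ be the polynomial part of $u_j$ on a wing, and let $P_0(s)$ be the asymptotic value of $t'$ on $\hat S$. In the coordinates $(x,z)=(\ell t,\ell t')$, the polynomial parts describe the graph $z=W=\sum\ell^{j+1}P_j(x/\ell,s)$. They solve the formal equation on their own. We claim that $\deg P_j\le j$. If this holds below $j$, the partial sum is a polynomial in $(\ell,x)$ divisible by $\ell$. Since $\{z=0\}$ is minimal, its mean curvature is smooth in $(\ell,x,s)$ and divisible by $\ell$. Now $\partial_t^2P_j$ cancels the part of this mean curvature that is homogeneous of degree $j-1$ in $(\ell,x)$, so it has degree at most $j-2$. This proves the claim.

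Truncate $p$ and $u$ at an order much larger than a given integer $q$. Cut off the decaying terms at $x\sim\ell^{3/4}$, which costs $O(\ell^\infty)$. Cut off $W$ near the boundary of the tube. Then \eqref{eq:twoscale} defines $\Sigma_\ell$, and embeddedness and (1) are clear. By Taylor's theorem, the mean curvature is $O(\ell^q)$ in $C^k$ where $y$ is bounded, and it is $H_W+O(\ell^q)$ on the wings. Here $H_W$, the mean curvature of the graph of $W$, satisfies
\[
|\nabla^jH_W|\le C\ell(\ell+x)^{q-j}.
\]

It remains to remove $H_W$ where $x\ge\ell^{1/2}$, without disturbing the transverse discs. Choose a non-negative symmetric tensor $h$ on the tube with positive trace on the two sheets. We can take $h=df\otimes df$ near each transverse disc, where $f$ is a defining function of the disc. Near a wing, put
\[
g_\ell=g+(z-W)\,a\,h .
\]
Each transverse disc stays minimal for any function $a$, because $df$ restricted to a deformation of it is of first order in the deformation. The metric is unchanged along the wing, whose mean curvature changes by exactly $-\frac12a\,\partial_\nu(z-W)\tr_Ph$. Choose $a$ on the wing to cancel $H_W$ for $x\ge2\ell^{1/2}$ and to vanish for $x\le\ell^{1/2}$. Extend it by a cutoff in $z/x$ to a narrow sector that misses the other wings. For $q$ large in terms of $k$ and $m$, we have $\|g_\ell-g\|_{C^k}\le C\ell$, and (2) holds.

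For (3), note that at most two other sheets come within $C\ell^2$ of a given disc. The angle with such a sheet is bounded below, except possibly where a transverse disc meets a bounded part of $S_s$. There the curvature of the Scherk piece is at least $c/\ell$, while that of the transverse disc is bounded. So the signed distance to the other sheet has a first or a second derivative bounded away from zero. It is therefore $O(\ell^6)$ only on a set of area $o(\ell^4)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:desing}]
We show that the number of colors can be lowered by one, keeping the surface tame and minimal, with an arbitrarily small change of $g$ in $C^k$ and of the varifold.

By Lemma \ref{lemm:general} we may assume normal crossings. If $\Gamma$ is empty, we merge the first two colors. Otherwise apply Lemma \ref{lemm:scherk}, with $k+5$ in place of $k$ and with $m$ large. Give a single color to the first two colors and the new Scherk pieces. It is injective, since the two colors met only along $\Gamma$. Components have only been joined, and transverse intersections and simple points persist outside the tube. So $\Sigma_\ell$ is tame with one color fewer. The same is true of its normal graphs of $C^1$ norm at most $\ell^7$.

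We now make $\Sigma_\ell$ exactly minimal. For each point of an $\ell^2$-net in $\Sigma_\ell$, choose a nearby point as in Lemma \ref{lemm:scherk}(3). Let $\Lambda$ be $\ell^{-12}$ times a sum of bump functions on the discs of radius $\ell^6$ about these points. The Poincar\'e inequality on discs of radius $C\ell^2$ gives
\[
\int|u|^2\le C\ell^4\log(1/\ell)\int\big(|\nabla u|^2+\Lambda|u|^2\big).
\]
Since $|A|^2\le C\ell^{-2}$, the Jacobi operator $L$ satisfies $-L+\Lambda\ge1$. Hence its inverse $C^{k+1,1/2}\to C^{k+3,1/2}$ is bounded by a power of $1/\ell$ that does not depend on $m$. The same holds for the constants in the nonlinear terms of the mean curvature. For large $m$, the contraction principle gives a smooth normal graph $u$ whose $g_\ell$-mean curvature is $\Lambda u$, with $\|u\|_{C^{k+3}}\le\ell^{m/2}$.

This mean curvature is supported at distance at least $\ell^6$ from all the other sheets. We cancel it by a conformal factor equal to one on the surface, with the appropriate normal derivative. For large $m$ this factor tends to one in $C^k$.

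After finitely many such steps only one color remains, so the immersion is an embedding. By Definition \ref{defi:tame}(3) the surface is connected. A last application of Lemma \ref{lemm:general} makes it non-degenerate. Since $k$ was arbitrary, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{theo:main}}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $\{\mathcal U_i\}$ be a countable basis for the weak topology on probability measures on $G$. Let $\mathcal O_{ij}$ be the set of metrics that admit a connected, embedded, non-degenerate closed minimal surface of area greater than $j$ with normalized varifold in $\mathcal U_i$. This set is open, by the implicit function theorem, so its boundary is nowhere dense. The metrics without Killing fields contain an open dense set \cite{Ebin}. Hence a generic metric $g$ has no Killing fields and lies on none of these boundaries.

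Let $V$ be stationary of unit mass for such a $g$, and suppose that $V\in\mathcal U_i$. Theorems \ref{theo:tame} and \ref{theo:desing} show that $g$ lies in the closure of $\mathcal O_{ij}$ for every $j$. Therefore $g\in\mathcal O_{ij}$. Letting $\mathcal U_i$ shrink to $V$ and $j\to\infty$ gives the required sequence. The converse holds because limits of stationary varifolds are stationary.
\end{proof}

\begin{thebibliography}{MNS19}

\bibitem[AA23]{AA} F. Al Assal, \emph{Limits of asymptotically Fuchsian surfaces in a closed hyperbolic $3$-manifold}, arXiv:2309.02164.

\bibitem[AL87]{AL} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. \textbf{40} (1987).

\bibitem[CM19]{CM} O. Chodosh and C. Mantoulidis, \emph{Minimal hypersurfaces with arbitrarily large area}, arXiv:1901.05893.

\bibitem[DH26]{DH} A. De Rosa and A. Halavati, \emph{The anisotropic Weyl law and Grassmannian equidistribution}, arXiv:2610.18599.

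\bibitem[Ebi70]{Ebin} D. Ebin, \emph{The manifold of Riemannian metrics}, Proc. Sympos. Pure Math. \textbf{15} (1970).

\bibitem[IMN18]{IMN} K. Irie, F. C. Marques and A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. \textbf{187} (2018).

\bibitem[JM83]{JM} L. Jorge and W. H. Meeks III, \emph{The topology of complete minimal surfaces of finite total Gaussian curvature}, Topology \textbf{22} (1983).

\bibitem[Kap97]{K1} N. Kapouleas, \emph{Complete embedded minimal surfaces of finite total curvature}, J. Differential Geom. \textbf{47} (1997).

\bibitem[Kap10]{K2} N. Kapouleas, \emph{Doubling and desingularization constructions for minimal surfaces}, arXiv:1012.5788.

\bibitem[KMS23]{KMS} J. Kahn, V. Markovic and I. Smilga, \emph{Geometrically and topologically random surfaces in a closed hyperbolic three manifold}, arXiv:2309.02847.

\bibitem[KV00]{KV} J. H. Kim and V. H. Vu, \emph{Concentration of multivariate polynomials and its applications}, Combinatorica \textbf{20} (2000).

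\bibitem[Li20]{Li} Y. Li, \emph{On the existence of minimal hypersurfaces with arbitrarily large area and Morse index}, arXiv:2001.07689.

\bibitem[LM85]{LM} R. Lockhart and R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa \textbf{12} (1985).

\bibitem[LMN18]{LMN} Y. Liokumovich, F. C. Marques and A. Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. \textbf{187} (2018).

\bibitem[MNS19]{MNS} F. C. Marques, A. Neves and A. Song, \emph{Equidistribution of minimal hypersurfaces for generic metrics}, Invent. Math. \textbf{216} (2019).

\bibitem[MP01]{MP} R. Mazzeo and F. Pacard, \emph{Constant mean curvature surfaces with Delaunay ends}, Comm. Anal. Geom. \textbf{9} (2001).

\bibitem[Sim97]{Simon} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations \textbf{5} (1997).

\bibitem[Son23]{Song} A. Song, \emph{Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. \textbf{197} (2023).

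\bibitem[SS21]{SS} J. Stevens and A. Sun, \emph{Existence of minimal hypersurfaces with arbitrarily large area and possible obstructions}, arXiv:2112.02389.

\bibitem[SZ21]{SZ} A. Song and X. Zhou, \emph{Generic scarring for minimal hypersurfaces along stable hypersurfaces}, Geom. Funct. Anal. \textbf{31} (2021).

\bibitem[Tra96]{Traizet} M. Traizet, \emph{Construction de surfaces minimales en recollant des surfaces de Scherk}, Ann. Inst. Fourier \textbf{46} (1996).

\bibitem[Tro12]{Tropp} J. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012).

\bibitem[Whi74]{Whitham} G. B. Whitham, \emph{Linear and nonlinear waves}, Wiley, 1974.

\bibitem[Whi19]{White} B. White, \emph{Generic transversality of minimal submanifolds and generic regularity of two-dimensional area-minimizing integral currents}, arXiv:1901.05148.

\end{thebibliography}

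\end{document}
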